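# Pathwise viscosity solutions for general Hamiltonians, and stochastic mean curvature flow through singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove well-posedness of the Lions–Souganidis equation
$$du=F(D^2u,Du,u,x,t)\,dt+\sum_{i=1}^m H_i(Du,u,x)\,d\mathbf W^i \tag{E}$$
for arbitrary smooth Hamiltonians, degenerate Isaacs operators $F$, and geometric rough paths of any Hölder exponent. No convexity or commutation is assumed. Solutions exist until their Lipschitz norm blows up, and depend Lipschitz continuously on the rough path. They are global for $u$-independent Hamiltonians under a linear growth condition, and for geometric equations. This gives a global level-set theory of mean curvature flow with space-dependent noise. If the Brownian noise has a positive mode, the flow of any closed embedded $C^2$ hypersurface almost surely never fattens. We also show that this flow is the sharp interface limit of the stochastic Allen–Cahn equation for all time.

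## 1. Introduction

### 1.1 Known results

Lions and Souganidis introduced pathwise viscosity solutions and treated Hamiltonians $H_i(p)$ [LS1, LS2]. Noise that is affine in $p$ can be removed by a flow transformation [CFO, BKMZ]. Beyond these cases, the best results we know are the following.

* **One signal, $H=H(p,x)$.** Friz, Gassiat, Lions and Souganidis [FGLS] treat quadratic Riemannian Hamiltonians. Extensions, notably to convex Hamiltonians, are in [Se1, So].
* **Several signals, $H_i=H_i(p,x)$.** Lions and Souganidis have a result for Brownian signals under global structural conditions on the $H_i$. It is sketched in [So, §9].
* **General $H_i(p,u,x)$.** Local classical solutions and a partial comparison principle are in [BKMZ]. The lack of a general pathwise theory is noted in [Se2, §3].
* **Mean curvature flow with space-dependent noise.** Xu and Zhou [XZ] construct the smooth flow and prove an Allen–Cahn limit, both for short times. The global Allen–Cahn limit is known for spatially constant noise [LS3]. For the Kawasaki–Ohta graph equation, Wu and Zhang [WZ] prove existence of martingale solutions, with small noise in dimensions three and higher.
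* **Fattening.** Deterministic mean curvature flow can fatten, and so lose uniqueness, from a smooth compact surface [IW]. Non-fattening and selection by noise were known for particular planar configurations [DLN, SY].

### 1.2 New results

Fix $\alpha\in(0,1)$ and put $N=\lfloor1/\alpha\rfloor$. A *driver* is a geometric $\alpha$-Hölder rough path over $\mathbb R^m$. On each $[0,T]$ it is a limit of smooth paths in the inhomogeneous rough path metric [FV]. Stratonovich Brownian motion is a driver for $1/3<\alpha<1/2$. We write $\varrho$ for the distance on $[0,T]$ between two drivers $\mathbf W,\tilde{\mathbf W}$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

Throughout,
$$F(M,p,r,x,t)=\inf_j\sup_l\big\{\operatorname{tr}(\sigma_{jl}\sigma_{jl}^{T}M)+f_{jl}\big\},$$
where $\sigma_{jl},f_{jl}$ are functions of $(p,r,x,t)$ and the index sets are arbitrary. All hypotheses are uniform in $j,l$, and we drop these indices. The coefficients are *regular* on a set of $(p,r,x)$ if, on that set:

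* the $H_i$ have bounded continuous derivatives of orders $0,\dots,N+4$;
* $\sigma$ and $f$ are bounded, Lipschitz in $(p,r,x)$, and uniformly continuous in $t$.

Constants may depend on these bounds, on the dimensions, on $\alpha$ and $T$, and on an upper bound for the rough path norms on $[0,T]$. Solutions are defined in §2.2 and §5.1.

**Theorem 1 (general equations).** Suppose the coefficients are regular on $\{|p|+|r|\le R,\ x\in\mathbb R^n\}$ for every $R$. Let $g\in W^{1,\infty}(\mathbb R^n)$.

(a) There are $T^*\in(0,\infty]$ and a solution $u$ of (E) on $[0,T^*)$ with $u(\cdot,0)=g$. For each $T<T^*$ it is bounded, uniformly continuous and Lipschitz in $x$ on $[0,T]$. The time $T^*$ is bounded below in terms of the norms of $g$ and $\mathbf W$. If $T^*<\infty$, then $\|u(t)\|_{W^{1,\infty}}\to\infty$ as $t\uparrow T^*$.

(b) Let $T<T^*$. Every bounded subsolution $v$ on $[0,T)$ with driver $\tilde{\mathbf W}$ satisfies
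$$\sup(v-u)\le C\big(\sup(v(\cdot,0)-g)_++\varrho\big),$$
and symmetrically for supersolutions. Here $C$ also depends on $\|v\|_\infty$ and $\sup_{t\le T}\|u(t)\|_{W^{1,\infty}}$. In particular, $u$ is unique among all bounded solutions.

(c) Suppose that, for $|p|\ge1+|r|$,
$$|\partial_x^\beta\partial_{p,r}^\gamma H_i|\le C|p|^{1-|\gamma|},\qquad |\partial_x^\beta\partial_{p,r}^\gamma f|+|p|\,|\partial_x^\beta\partial_{p,r}^\gamma\sigma|\le C|p|^{1-|\gamma|},\tag{1.1}$$
for $|\beta|+|\gamma|\le N+4$ and $|\beta|+|\gamma|\le1$ respectively. Then $T^*<\infty$ only if $u$ is unbounded.

(d) Suppose in addition that $H_i$ and $\sigma$ do not depend on $r$, and that $f$ is uniformly Lipschitz in $r$. Then $T^*=\infty$. Global existence, comparison and continuous dependence on $(g,\mathbf W)$ then hold for all $g\in BUC(\mathbb R^n)$.

The growth exponent $1$ cannot be increased (§5.4). Part (d) covers the Kawasaki–Ohta equation
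$$du=\langle Du\rangle\operatorname{div}\big(Du/\langle Du\rangle\big)\,dt+\langle Du\rangle^{1/2}\sum_i a_i(x)\circ dW^i$$
in every dimension and at every noise intensity. Indeed, one takes $\sigma=I-p\otimes p/(\langle p\rangle+\langle p\rangle^2)$.

We call (E), posed on $\mathbb R^d$, *geometric* if:

* the coefficients do not depend on $r$ and are regular on $\{1/2\le|p|\le2\}$;
* $H_i$ and $f$ are positively $1$-homogeneous in $p$;
* $\sigma$ is $0$-homogeneous in $p$, and $\sigma^Tp=0$.

The main example is stochastic mean curvature flow, with $a_i\in C_b^{N+4}$:
$$du=|Du|\operatorname{div}(Du/|Du|)\,dt+|Du|\sum_i a_i(x)\,d\mathbf W^i.\tag{1.2}$$
*Subflows* and *superflows* are the closed space-time sets modelled on $\{v\ge c\}$ for a subsolution $v$ and on $\{v\le c\}$ for a supersolution $v$.

**Theorem 2 (fronts).** Let the equation be geometric.

(a) If $A$ is a subflow for $\mathbf W$ and $B$ is a superflow for $\tilde{\mathbf W}$, then
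$$\operatorname{dist}(A_s,B_s)\le C\big(\operatorname{dist}(A_t,B_t)+\varrho\big),\qquad 0\le s\le t\le T.$$

(b) For each $g\in BUC(\mathbb R^d)$, with modulus of continuity $\omega_g$, there is a unique global solution $u$. It belongs to $BUC(\mathbb R^d\times[0,T])$ for every $T$, and for smooth drivers it is the classical viscosity solution. Every subsolution $v$ with driver $\tilde{\mathbf W}$ satisfies
$$v(x,t)-u(y,t)\le\sup(v(\cdot,0)-g)+\omega_g\big(C(|x-y|+\varrho)\big),\qquad t\le T,\tag{1.3}$$
and symmetrically for supersolutions.

(c) The set $\{u\ge0\}$ is the largest subflow starting in $\{g\ge0\}$. The set $\{u\le0\}$ is the largest superflow starting in $\{g\le0\}$.

**Theorem 3 (noise prevents fattening).** Let the equation be geometric and let $\mathbf W$ be Stratonovich Brownian motion. Assume that $\sum_i e_iH_i(p,x)\ge|p|$ for some $e\in\mathbb R^m$. Let $E$ be a bounded open set with $C^2$ boundary, and let $g\in BUC$ satisfy $\{g>0\}=E$ and $\{g\ge0\}=\bar E$. Then, almost surely:

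* $\{u=0\}=\partial\{u>0\}=\partial\{u<0\}$ in $\mathbb R^d\times[0,\infty)$;
* this set has Lebesgue measure zero;
* every one of its time slices has empty interior.

By Theorem 2(c), every weak evolution of $E$ therefore lies between $\{u>0\}$ and its closure. In this sense the flow is almost surely unique through all singularities. For (1.2), the hypothesis says that some linear combination of the $a_i$ is uniformly positive. It holds if the noise has a constant mode, however small. To our knowledge, Theorem 3 is new even for spatially constant noise.

**Theorem 4 (sharp interface limit).** Let $W^\varepsilon$ be smooth paths converging to a driver $\mathbf W$ on $[0,T]$. Assume $\dot W^\varepsilon(0)=0$ and
$$\varepsilon^2\big(\|\dot W^\varepsilon\|_\infty^3+\|\ddot W^\varepsilon\|_\infty\big)\to0 .\tag{1.4}$$
For $g\in BUC(\mathbb R^d)$, let $U^\varepsilon$ be the bounded solution of
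$$U_t=\Delta U+\varepsilon^{-2}(U-U^3)+\varepsilon^{-1}\sum_i a_i(x)\dot W^{\varepsilon,i},\qquad U(\cdot,0)=\tanh(g/\varepsilon).$$
Let $u$ solve (1.2) with datum $g$ and with $c_0a_i$ in place of $a_i$, where $c_0=3/\sqrt2$. Then $U^\varepsilon\to\pm1$ uniformly on $\{\pm u\ge\eta,\ t\le T\}$ for every $\eta>0$.

For Brownian motion mollified by a causal kernel at scale $\varepsilon^\gamma$, with $0<\gamma<4/3$, the hypotheses hold in probability, and so does the conclusion. Under the assumptions of Theorem 3, this identifies the limit almost everywhere.

Our global results do not include those of [FGLS, Se1, So] for special superlinear Hamiltonians. Theorem 4 does not cover the nonlinear diffusions of [XZ].

### 1.3 Method

Testing with characteristics, the doubled equation, and sup-convolution along test functions are ideas of Lions and Souganidis. The obstacle in the general case is that the doubled equation with datum $\lambda|x-y|^2$ may stay smooth only for a time that vanishes as $\lambda\to\infty$.

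We solve it instead with datum $\varepsilon\ell((x-y)/\varepsilon)$, and only where $(x-y)/\varepsilon$ lies in a fixed compact set. In these variables its characteristics are difference quotients of a single flow. The existence time is therefore independent of $\varepsilon$. The rest of the argument stays inside this region: for fronts by working with sets, and for (E) by induction on scales.

The set formulation follows [I, BSS], and the passage to graphs follows [Ev].

## 2. Waves and flows of sets

In §§2–4 the equation is geometric. Statements about subsolutions have symmetric versions for supersolutions, with the same proofs. We write $\mathbb B_r(x)$ for a closed ball.

### 2.1 Waves

Let $\Theta_{s,t}(x,p)=(X,P)$ be the flow of
$$dX=-\sum_iD_pH_i(P,X)\,d\mathbf W^i,\qquad dP=\sum_iD_xH_i(P,X)\,d\mathbf W^i.$$
For $x\in\mathbb R^d$, $p$ in a compact subset of $\mathbb R^d\setminus\{0\}$, and $|t-s|$ small,
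$$\|\Theta_{s,t}-\mathrm{id}\|_{C^2}\le C|t-s|^\alpha,\qquad\|\Theta_{s,t}-\tilde\Theta_{s,t}\|_{C^1}\le C\varrho.\tag{2.1}$$
This follows from Lyons' theorem [FV, Ch. 10]: solutions of rough differential equations with $C_b^{N+1}$ vector fields are $\alpha$-Hölder in time and locally Lipschitz in the driver. Apply it to the system for $(\Theta,D\Theta,D^2\Theta)$, cut off in all variables except $x$. The cutoff is not reached in short time.

Euler's identity shows that the flow preserves the one-form $p\cdot dx$ when the driver is smooth. By (2.1), the same is true for all drivers. Two other flows preserve the corresponding one-form:

* the *parametrised flow* $\Theta\times\mathrm{id}$, which fixes an extra variable $\xi$ and its momentum;
* the *doubled flow* $(x,y,p,-q)\mapsto(X,Y,P,-Q)$, where $(X,P)=\Theta(x,p)$ and $(Y,Q)=\tilde\Theta(y,q)$.

A *wave* for any of these flows is a locally defined function $\Phi(x,t)$ with $\Phi,D\Phi,D^2\Phi$ continuous and with the following property. Along each characteristic $(X_t,P_t)=\Theta_{s,t}(x,D\Phi(x,s))$, as long as it remains in the domain,
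$$\Phi(X_t,t)=\Phi(x,s),\qquad D\Phi(X_t,t)=P_t.$$
For a smooth driver, a wave of $\Theta$ is a classical solution of $\Phi_t=\sum_iH_i(D\Phi,x)\dot W^i$ with $D\Phi\neq0$. If $\Phi,\tilde\Phi$ are waves of $\Theta,\tilde\Theta$, then $\Phi(x,t)-\tilde\Phi(y,t)$ is a doubled wave.

**Lemma 5.**

(a) Let $\varphi\in C^2$ and $(X_t,P_t)(z)=\Theta_{s,t}(z,D\varphi(z))$. As long as $X_t$ is a diffeomorphism onto its image, $\Phi(X_t(z),t)=\varphi(z)$ defines a wave. In particular, waves exist locally for any $C^2$ datum whose gradient is in the domain of the flow. They depend continuously on the driver, together with two space derivatives.

(b) Let $D$ be compact and $I$ an interval containing $t_0$. Two waves that are ordered on $(D\times\{t_0\})\cup(\partial D\times I)$ are ordered on $D\times I$.

(c) Let $X_t$ be the characteristic of $\Phi$ through $(x_0,t_0)$. For $\mu>0$, let $\Phi^\mu$ have datum $\Phi(\cdot,t_0)+2\mu|x-x_0|^2$. Then $\Phi^\mu\ge\Phi+\mu|x-X_t|^2$ near $(x_0,t_0)$.

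*Proof.* (a) Preservation of $p\cdot dx$ gives $P_t\cdot dX_t=d\varphi$. Hence $D\Phi=P_t\circ X_t^{-1}$, which is $C^1$. The remaining claims follow from (2.1) and the inverse function theorem.

(b) Suppose the difference has a negative minimum over $D$ at some time. There the gradients agree, so the two waves share a characteristic, along which their difference is constant. Followed towards $t_0$, this characteristic reaches either $\partial D$ or time $t_0$. Both give a contradiction.

(c) The two waves have the same value and gradient at $X_t$. By continuity, $D^2(\Phi^\mu-\Phi)\ge2\mu I$ nearby. ∎

### 2.2 Subflows and superflows

Let $\Gamma\subset\mathbb R^d\setminus\{0\}$ be an open cone and $I$ a time interval. A relatively closed set $A\subset\mathbb R^d\times I$, with slices $A_t$, satisfies the *sub-inequality in $\Gamma$* if the following holds. Whenever $\Phi$ is a wave, $\psi\in C^1$, and $(\Phi+\psi(t))|_A$ has a local minimum at $(x_0,t_0)$, with $t_0$ interior to $I$ and $D\Phi(x_0,t_0)\in\Gamma$, then
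$$\psi'(t_0)\le F(D^2\Phi,D\Phi,x_0,t_0).\tag{2.2}$$
The *super-inequality* uses local maxima and the reverse inequality.

A *subflow* is a set that satisfies the sub-inequality in $\mathbb R^d\setminus\{0\}$ and does not nucleate. The latter means that each of its points after the initial time is a limit of its points at strictly earlier times. *Superflows* are defined in the same way with the super-inequality.

A bounded upper semicontinuous $v$ is a *subsolution* if every $\{v\ge c\}$ is a subflow. A bounded lower semicontinuous $v$ is a *supersolution* if every $\{v\le c\}$ is a superflow. A *solution* is both.

**Remark 6.** Inequality (2.2) remains valid if the minimum holds only up to an error $o(1)|t-t_0|$, where $o(1)\to0$ as $(x,t)\to(x_0,t_0)$.

Indeed, where $|x-X_t|\le|t-t_0|^{1/3}$, the error is bounded by a $C^1$ function of $t$ that vanishes to first order at $t_0$. Elsewhere it is at most $|x-X_t|^3$. Add the first bound to $\psi$, replace $\Phi$ by $\Phi^\mu$, and let $\mu\to0$.

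**Lemma 7.**

(a) *Stability.* Suppose $\mathbf W^k\to\mathbf W$, the set $A^k$ satisfies the sub-inequality for $\mathbf W^k$, and $A^k\to A$ in the sense of Kuratowski. Then $A$ satisfies the sub-inequality for $\mathbf W$.

(b) *Barriers.* Let $A$ be a subflow and $K$ compact. Let $\Phi$ be a wave with $F(D^2\Phi,D\Phi,x,t)\le V$ on $K\times[s,s']$. On $A\cap(K\times[s,s'))$, the function $\Phi+V(t-s)$ is bounded below by its infimum over the points with $t=s$ or $x\in\partial K$.

(c) *Continuity.* For each $r>0$ there is $h>0$ such that every subflow and superflow satisfies $A_t\subset A_s+\mathbb B_r(0)$ for $s\le t\le\min(s+h,T)$.

*Proof.* (a) Given a test $(\Phi,\psi)$, the function $\Phi^\mu+\psi+(t-t_0)^2$ has a strict local minimum on $A$. Replace $\Phi^\mu$ by the $\mathbf W^k$-wave with the same datum. The resulting functions have local minima on $A^k$ converging to $(x_0,t_0)$. Let $k\to\infty$ and then $\mu\to0$.

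(b) Add $\nu/(s'-t)$ with $\nu>0$. By (2.2), the minimum cannot be interior. Let $\nu\to0$.

(c) Suppose $A_s$ misses $\mathbb B_{4r}(x_0)$. Let $\Phi$ have datum $|x-x_0|$ near $K=\{r\le|x-x_0|\le4r\}$. By (2.1), there are $V$ and $h$, independent of $x_0$ and $s$, such that (b) applies and
$$\big|\Phi+V(t-s)-|x-x_0|\big|\le r/2\quad\text{on }K\times[s,s+h].$$
Suppose $A$ first meets $\mathbb B_r(x_0)$ at a time $s'\le s+h$. Before $s'$, it can meet $\partial K$ only on the outer sphere. So (b) gives $|x-x_0|\ge3r$ on $A_t$ for $s\le t<s'$. This contradicts the absence of nucleation at $s'$. Renaming $4r$ as $r$ gives the claim. ∎

## 3. A minimum principle uniform in the scale

Fix a compact set $K\subset\mathbb R^d$ and a function $\ell$ that is $C^2$ near $K$, with $D\ell(K)\subset\Gamma$.

**Proposition 8.** There is a constant $C$ with the following property. For every $\delta>0$ there are $\tau,c>0$ such that, whenever $0<\varepsilon\le1$, $\varrho\le c\varepsilon$ and $0<\beta\le c$, the doubled wave with datum
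$$w(x,y,s)=\varepsilon\ell(z)+\varepsilon\beta\langle y\rangle,\qquad z=(x-y)/\varepsilon,$$
exists near $\{z\in K\}$ for $s\le t\le s+\tau$. On this set:

1. $|w/\varepsilon-\ell(z)-\beta\langle y\rangle|\le\delta$;
2. $D_xw$ and $-D_yw$ lie in a fixed compact subset of $\Gamma$, and $|D_xw+D_yw|\le C\varepsilon$;
3. $D^2w\,(\xi,\xi')\cdot(\xi,\xi')\le C\big(\varepsilon^{-1}|\xi-\xi'|^2+\varepsilon|\xi'|^2\big)$.

*Proof.* Parametrise the characteristics by $(y,z)\in\mathbb R^d\times U$, where $U$ is a small neighbourhood of $K$. At time $s$,
$$(y,-D_yw)=\zeta:=\big(y,\;D\ell(z)-\varepsilon\beta D\langle y\rangle\big),\qquad(x,D_xw)=\zeta+\varepsilon\vartheta,\quad\vartheta:=\big(z,\;\beta D\langle y\rangle\big).$$
The functions $\vartheta,D\vartheta,D\zeta$ are bounded uniformly in $\varepsilon$ and $\beta$. For small $c$, the momenta on the segment from $\zeta$ to $\zeta+\varepsilon\vartheta$ lie in a fixed compact subset of $\Gamma$.

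At time $t$, the two points are $\zeta_t=\tilde\Theta_{s,t}(\zeta)$ and $\zeta_t+\varepsilon\vartheta_t$, where
$$\vartheta_t=\int_0^1D\Theta_{s,t}(\zeta+\lambda\varepsilon\vartheta)\,\vartheta\,d\lambda+\varepsilon^{-1}(\Theta_{s,t}-\tilde\Theta_{s,t})(\zeta).$$
By (2.1), as functions of $(y,z)$,
$$\|\zeta_t-\zeta\|_{C^1}+\|\vartheta_t-\vartheta\|_{C^1}\le C(\tau^\alpha+c).\tag{3.1}$$

Write $\zeta_t=(Y,Q)$ and $\vartheta_t=(Z,R)$. For small $\tau$ and $c$, the map $(y,z)\mapsto(Y,Z)$ is $C^1$-close to the identity. After shrinking $U$, it is a diffeomorphism onto a neighbourhood of $\mathbb R^d\times K$, and its inverse has derivative of norm at most $2$. To see this, cut off its difference from the identity in the $z$ variable, which gives a small global perturbation of the identity.

Lemma 5(a) now gives the wave. It has the form
$$w(x,y,t)=\varepsilon\Psi\big(y,(x-y)/\varepsilon,t\big),\qquad\Psi(Y,Z,t)=\ell(z)+\beta\langle y\rangle .$$
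Claims 1 and 2 follow from (3.1), since $D_xw=Q+\varepsilon R$ and $-D_yw=Q$.

These two identities also say that $D\Psi=(R,\,Q+\varepsilon R)$. The right side has bounded derivative in $(y,z)$, and hence in $(Y,Z)$. Thus $|D^2\Psi|\le C$, and the chain rule gives claim 3. ∎

For the rest of this section, $A$ satisfies the sub-inequality in $\Gamma$ for $\mathbf W$, and $B$ satisfies the super-inequality in $\Gamma$ for $\tilde{\mathbf W}$. Put
$$\mathcal Z=\{(x,y,t):x\in A_t,\ y\in B_t\}.$$

**Lemma 9 (theorem on sums).** Let $w$ be a doubled wave and $\psi\in C^1$. Suppose $(w+\psi)|_{\mathcal Z}$ has a local minimum at $(x_0,y_0,t_0)$, with $t_0$ interior. Suppose that at this point $p=D_xw$ and $q=-D_yw$ lie in $\Gamma$. Then for every $\eta>0$ there are symmetric matrices $M_1,M_2$ with
$$\begin{pmatrix}M_1&0\\0&-M_2\end{pmatrix}\le D^2w+\eta I,\qquad\psi'(t_0)\le F(M_1,p,x_0,t_0)-F(M_2,q,y_0,t_0).$$

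*Proof.* Normalise $w(x_0,y_0,t_0)=\psi(t_0)=0$.

*Step 1: separation of variables.* Let $\mathcal Q(\xi,\xi')$ be the quadratic form with Hessian $D^2w(x_0,y_0,t_0)+\frac\eta2I$. Let $\Phi(x,\xi,t)$ and $\tilde\Phi(y,\xi',t)$ be the parametrised waves, for $\mathbf W$ and $\tilde{\mathbf W}$, whose data at $t_0$ are
$$p\cdot(x-x_0)+\Lambda|x-x_0-\xi|^2,\qquad q\cdot(y-y_0)-\Lambda|y-y_0-\xi'|^2 .$$
Put $\mathcal E=\Phi-\tilde\Phi+\mathcal Q-w$.

As $\Lambda\to\infty$, the inf-convolution of $\mathcal Q$ with $\Lambda|\cdot|^2$ is a quadratic form tending to $\mathcal Q$. So we can fix $\Lambda$, and then a small $r$, such that for all $\xi,\xi'$,
$$\mathcal E|_{t=t_0}\ge\tfrac\eta8\big(|x-x_0|^2+|y-y_0|^2\big)\quad\text{on }D=\mathbb B_r(x_0)\times\mathbb B_r(y_0).\tag{3.2}$$
For $(\xi,\xi',t)$ near $(0,0,t_0)$, continuity gives $\mathcal E>0$ on $\partial D$. Lemma 5(b) then gives $\mathcal E\ge0$ on $D$.

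Define
$$\bar u(\xi,t)=\max_{x\in\mathbb B_r(x_0)}\big(\mathbf 1_A-1-\Phi\big),\qquad\bar v(\xi',t)=\min_{y\in\mathbb B_r(y_0)}\big(1-\mathbf 1_B-\tilde\Phi\big).$$
These are upper and lower semicontinuous respectively. For small $r$, the hypothesis gives $\mathbf 1_A(x,t)+\mathbf 1_B(y,t)-2\le w+\psi$ on $D$ for $t$ near $t_0$. Therefore
$$\bar u(\xi,t)-\bar v(\xi',t)\le\mathcal Q(\xi,\xi')+\psi(t)\tag{3.3}$$
near $(0,0,t_0)$, and $\bar u(0,t_0)=\bar v(0,t_0)=0$.

By (3.2), $x_0$ is the only maximiser for $\bar u(0,t_0)$. So maximisers tend to $x_0$ as $(\xi,t,\bar u)\to(0,t_0,0)$. Moreover, there is $\nu>0$ such that, for $(\xi,t)$ near $(0,t_0)$ with $\bar u(\xi,t)\ge-\nu$, all maximisers are interior and belong to $A_t$.

*Step 2: transfer of jets.* Let $(b,\pi,M)$ be a parabolic superjet of $\bar u$ at such a point $(\hat\xi,\hat t)$, with maximiser $\hat x$. We claim that
$$b\le F\big(M+(D_x+D_\xi)^2\Phi,\;D_x\Phi,\;\hat x,\;\hat t\big).\tag{3.4}$$

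For $\mu>0$, let $\theta(\xi)$ be a quadratic polynomial with gradient $\pi$ and Hessian $M+\mu I$ at $\hat\xi$. There is $\psi_1\in C^1$ with $\psi_1'(\hat t)=b$ such that $\bar u-\theta-\psi_1$ has a local maximum at $(\hat\xi,\hat t)$. Then $\Phi+\theta+\psi_1$ has a local minimum at $(\hat x,\hat\xi,\hat t)$ on the set $\{x\in A_t\}$. At this point $D_\xi(\Phi+\theta)=0$. Since $\mu$ was arbitrary, also $D_\xi^2\Phi+M\ge0$, and hence $D_\xi^2(\Phi+\theta)\ge\mu I$.

The implicit function theorem gives a unique local solution $\xi(x,t)$ of $D_\xi(\Phi+\theta)=0$. It is a local minimiser in $\xi$. Put
$$\Phi^\sharp(x,t)=(\Phi+\theta)(x,\xi(x,t),t).$$
Then $D\Phi^\sharp=D_x\Phi$, which is $C^1$ in $x$. Along characteristics of the parametrised flow, $\xi$, $D_\xi\Phi$ and $\Phi$ are constant. Hence $\Phi^\sharp$ is a wave.

The function $\Phi^\sharp+\psi_1$ has a local minimum on $A$ at $(\hat x,\hat t)$. Comparing $\xi(x,\hat t)$ with the competitor $\hat\xi+x-\hat x$ gives
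$$D^2\Phi^\sharp\le M+\mu I+(D_x+D_\xi)^2\Phi.$$
Now (2.2), ellipticity and $\mu\to0$ give (3.4). The symmetric statement holds for $\bar v$.

*Step 3: the classical theorem.* Replace $\bar u,\bar v$ by $\max(\bar u,-\nu)$ and $\min(\bar v,\nu)$. By semicontinuity, (3.3) persists in a smaller neighbourhood. Where $\bar u<-\nu$, the new function is locally constant. Elsewhere its superjets are superjets of $\bar u$.

So (3.4) and its counterpart for $\bar v$ give the one-sided bounds on time derivatives required by the parabolic theorem on sums [CIL, Theorem 8.3]. That theorem provides a limiting superjet $(b_1,0,M_1)$ and a limiting subjet $(b_2,0,M_2)$ at $(0,t_0)$ with
$$b_1-b_2=\psi'(t_0),\qquad\operatorname{diag}(M_1,-M_2)\le D^2\mathcal Q+\tfrac\eta2I.$$
At $(x_0,0,t_0)$ we have $D_x\Phi=p$ and $(D_x+D_\xi)^2\Phi=0$. Passing to the limit in (3.4) gives $b_1\le F(M_1,p,x_0,t_0)$. Likewise $b_2\ge F(M_2,q,y_0,t_0)$. ∎

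**Proposition 10 (minimum principle).** For every $\delta>0$ there are $\tau,c>0$ with the following property. Let $0<\varepsilon\le1$, $\varrho\le c\varepsilon$ and $s<s'\le s+\tau$, and put
$$S_t=\{(x-y)/\varepsilon:\ x\in A_t,\ y\in B_t\}.$$
Suppose $\ell\ge0$ on $K\cap S_s$, and on $\partial K\cap S_t$ for all $t\in[s,s')$. Then $\ell\ge-\delta$ on $K\cap S_t$ for all $t\in[s,s')$.

The constants do not depend on the modulus of continuity of $\sigma,f$ in $t$.

*Proof.* Take $w$ from Proposition 8, with $\delta/3$ in place of $\delta$. Minimise
$$w/\varepsilon+C_1(t-s)+\nu/(s'-t)\quad\text{over }\mathcal Z\cap\{z\in K,\ s\le t<s'\}.$$
If this set is nonempty, the minimum is attained, because $\beta,\nu>0$.

Suppose it is attained with $t>s$ and $z\notin\partial K$. Apply Lemma 9 with $\eta=\varepsilon$, and test its matrix inequality on the pairs of corresponding columns of $\sigma(p,x,t)$ and $\sigma(q,y,t)$. Since $|x-y|+|p-q|\le C\varepsilon$, Proposition 8 gives
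$$\varepsilon C_1<\sup_{j,l}\Big\{\frac C\varepsilon|\sigma(p,x,t)-\sigma(q,y,t)|^2+C\varepsilon+|f(p,x,t)-f(q,y,t)|\Big\}\le C_2\varepsilon.$$
Choosing $C_1=C_2$ excludes this case.

So the minimum is attained where $\ell(z)\ge0$, and it is at least $-\delta/3$. At any fixed admissible point, letting $\beta,\nu\to0$ gives $\ell(z)\ge-2\delta/3-C_1\tau$. Finally, decrease $\tau$ so that $C_1\tau\le\delta/3$. ∎

## 4. Proof of Theorem 2

**(a)** Put $D(t)=\operatorname{dist}(A_t,B_t)$. Use Proposition 10 with
$$K=\{1/4\le|z|\le1\},\qquad\ell(z)=|z|-1,\qquad\delta=1/4.$$
Suppose $0<\varepsilon\le1$, $D(s)\ge\varepsilon$ and $\varrho\le c\varepsilon$. We claim that $D\ge\varepsilon/2$ on $[s,s+\tau]$.

If $D\ge\varepsilon/2$ on $[s,s')$, then $S_t$ misses the inner boundary of $K$. The proposition then improves the bound to $D\ge3\varepsilon/4$ on $[s,s')$. By Lemma 7(c), $D$ drops by at most $\varepsilon/4$ within a fixed time $h(\varepsilon)$. The claim follows by continuation.

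Iterate the claim $k=\lceil T/\tau\rceil$ times, starting with $\varepsilon=\min(D(s),1)$. Either $\varrho>c2^{-k}\varepsilon$ or $D(t)\ge2^{-k}\varepsilon$. Thus
$$\min(D(s),1)\le C(D(t)+\varrho).$$
Lemma 7(c) also gives $D(s)\le D(t)+C$. These two bounds prove (a).

**(b)** First let $u$ be any supersolution with $u(\cdot,0)\ge g$. Apply (a) to $A=\{v\ge v(x,t)\}$ and $B=\{u\le u(y,t)\}$. It gives $\operatorname{dist}(A_0,B_0)\le C(|x-y|+\varrho)$, which implies (1.3). Uniqueness follows.

Next let the driver be smooth. We use two standard facts about classical viscosity solutions of geometric equations [G, BSS].

* Perron's method gives a bounded function $u$ whose semicontinuous envelopes $u^*,u_*$ are a subsolution and a supersolution, both equal to $g$ at $t=0$. The initial barriers are $g(x_0)\pm\big(\eta+C_\eta(\langle x-x_0\rangle-1)+C'_\eta t\big)$.
* The indicators of $\{u^*\ge c\}$ and $\{u_*>c\}$ are again a subsolution and a supersolution.

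Waves are now classical test functions, so $A=\{u^*\ge c\}$ satisfies (2.2). If $A$ nucleated, then $\mathbf 1_A-t$ would have a local maximum, which would give $1\le0$. So $u^*$ is a subsolution in our sense, and likewise $u_*$ is a supersolution. By (1.3), $u^*=u_*$.

For a general driver, take smooth $W^k\to\mathbf W$. By (1.3), the solutions $u^k$ have a common spatial modulus and converge uniformly to some $u$. Lemma 7(c) gives
$$\min_{\mathbb B_r(x)}u^k(\cdot,s)\le u^k(x,t)\le\max_{\mathbb B_r(x)}u^k(\cdot,s)\qquad\text{for }0\le t-s\le h(r).\tag{4.1}$$
These inequalities pass to $u$. They show that $u$ is uniformly continuous and that its level sets do not nucleate. Lemma 7(a), applied to $A^k=\{u^k\ge c-\|u^k-u\|_\infty\}$, shows that $\{u\ge c\}$ is a subflow. Symmetrically, $\{u\le c\}$ is a superflow.

**(c)** If $A_0\subset\{g\ge0\}$, then $\operatorname{dist}(A_0,\{g\le-\eta\})>0$ for every $\eta>0$. By (a), the subflow $A$ misses $\{u\le-\eta\}$. The statement for superflows is symmetric. ∎

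## 5. Proof of Theorem 1

### 5.1 Definition of solutions, and lifting to graphs

A *test function* is a locally defined $\varphi(x,t)$, with $\varphi,D\varphi,D^2\varphi$ continuous, whose jet $(x,\varphi,D\varphi)$ is transported by the characteristic system
$$dX=-D_pH\,d\mathbf W,\qquad dR=(H-P\cdot D_pH)\,d\mathbf W,\qquad dP=(D_xH+P\,\partial_rH)\,d\mathbf W.\tag{5.1}$$
A bounded upper semicontinuous $v$ is a *subsolution* of (E) if
$$\psi'(t_0)\le F(D^2\varphi,D\varphi,v,x_0,t_0)$$
whenever $\psi\in C^1$ and $v-\varphi-\psi(t)$ has a local maximum at an interior point $(x_0,t_0)$ at which $v=\varphi$. Supersolutions are defined symmetrically, and a solution is both. For $H$ independent of $r$, this is the local form of the Lions–Souganidis definition. Lemma 5(c) and Remark 6 hold here with the same proofs.

Let $\chi(p,r)$ be smooth with compact support. The *truncated equation* has coefficients $\chi H_i,\chi\sigma,\chi f$. Truncation does not affect the viscosity inequalities at jets near which $\chi=1$.

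The *lift* of the truncated equation is an equation on $\mathbb R^{n+1}\ni(x,r)$. At the covector $\lambda(p,-1)$, with $\lambda>0$, its coefficients are
$$\lambda\chi H_i,\qquad\chi J\sigma,\qquad\lambda\chi f,\qquad\text{where }J=\begin{pmatrix}I\\p^T\end{pmatrix}.$$
They vanish at all other covectors. The lift is geometric. Differentiation shows that its characteristics project to those of (5.1) for $\chi H$.

**Lemma 11.** Let $G\subset\mathbb R^n$ be open. A function $v$ satisfies the truncated subsolution inequality for all tests with $D\varphi\in G$ if and only if its subgraph $A=\{r\le v(x,t)\}$ satisfies the lifted sub-inequality in $\{\lambda(p,-1):\lambda>0,\ p\in G\}$. The same holds for supersolutions and epigraphs.

*Proof.* By homogeneity, normalise a lifted wave so that $\Phi=0$ and $\partial_r\Phi=-1$ at the contact point, and take $\psi(t_0)=0$. The zero set of $\Phi$ is locally the graph of a test function $\varphi$. Every test function arises in this way, from the datum $\varphi(x,t_0)-r$.

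At the contact point $D^2\varphi=J^TD^2\Phi\,J$, so the two operators take the same value. Nearby, $\Phi=(1+o(1))(\varphi-r)$. Hence:

* if $\Phi+\psi\ge0$ on $A$, then $v\le\varphi+\psi+o(1)|t-t_0|$;
* if $v\le\varphi+\psi$, then $\Phi+\psi\ge-o(1)|t-t_0|$ on $A$.

Remark 6 gives both implications. ∎

### 5.2 Induction on scales

**Proposition 12.** For every $L\ge1$ there are $\tau,c>0$ with the following property. Let $v$ be a subsolution and $u$ a supersolution on $[s,s')$, with $s'\le s+\tau$, for drivers at distance $\varrho$. Assume $|u|,|v|\le L$, and let $\varepsilon_0\ge\varrho/c$. If
$$v(x,s)-u(y,s)\le L\max(|x-y|,\varepsilon_0)\quad\text{for all }x,y,$$
then
$$v(x,t)-u(y,t)\le2L\max(|x-y|,\varepsilon_0)\quad\text{for all }x,y\text{ and }t\in[s,s').$$

*Proof.* Truncate with $\chi=1$ on $\{|p|,|r|\le6L\}$. Let $A$ be the subgraph of $v$ and $B$ the epigraph of $u$, and apply Lemma 11 with $G=\{|p|<5L\}$. Write $z=(z',z_{n+1})$, and take $\tau,c$ from Proposition 10 with
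$$K=\{|z'|\le8,\ 0\le z_{n+1}\le17L\},\qquad\ell=L(1+|z'|^2/4)-z_{n+1},\qquad\delta=1/2.$$
Put
$$\omega(\varepsilon)=\sup\{v(x,t)-u(y,t):|x-y|\le\varepsilon,\ s\le t<s'\}.$$
For $0<\varepsilon\le1$ with $\varepsilon\ge\varepsilon_0$, we claim that
$$\omega(8\varepsilon)\le16L\varepsilon\quad\Longrightarrow\quad\omega(\varepsilon)\le2L\varepsilon.\tag{5.2}$$

The premise gives $z_{n+1}\le16L$ on $K\cap S_t$. So $S_t$ misses the top of $K$, and $\ell\ge0$ wherever $S_t$ meets the side or the bottom. On $K\cap S_s$ we have
$$z_{n+1}\le L\max(|z'|,1)\le L(1+|z'|^2/4),$$
so $\ell\ge0$ there too. Proposition 10 gives $z_{n+1}\le5L/4+1/2\le2L$ for all $z\in S_t$ with $|z'|\le1$. This proves (5.2).

For $\varepsilon\ge1$, the bound $\omega(\varepsilon)\le2L\varepsilon$ follows from $|u|,|v|\le L$. By (5.2) and induction, it holds for every positive $\varepsilon\ge\varepsilon_0$. ∎

### 5.3 Parts (a) and (b)

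**(b)** Let $L\ge1$ bound $|u|$, $|v|$ and the Lipschitz constant of $u$. Put $\Delta(t)=\sup(v(\cdot,t)-u(\cdot,t))_+$. Proposition 12 applies at any time $s$, with $2L$ in place of $L$ and $\varepsilon_0=\Delta(s)/L+\varrho/c$. It gives
$$\Delta(t)\le4\Delta(s)+4L\varrho/c\qquad\text{for }s\le t<s+\tau.$$
Finitely many iterations prove (b), for any bounded Lipschitz solution $u$.

**(a)** Let $L=\|g\|_{W^{1,\infty}}+3$. Truncate with $\chi=1$ on $\{|p|\le3L,\ |r|\le L-1\}$ and $\chi=0$ for $|r|\ge L$. Take smooth $W^k\to\mathbf W$.

The constants $\pm L$ solve the truncated equations, and the initial barriers of §4 apply. So Perron's method gives classical viscosity solutions $u^k$, possibly discontinuous, with $|u^k|\le L$ and with both envelopes equal to $g$ at $t=0$.

Apply Proposition 12 to these envelopes, for the truncated equation. On an interval $[0,\tau)$ independent of $k$, it shows that each $u^k$ is continuous and $2L$-Lipschitz in $x$. It also shows that $(u^k)$ is uniformly Cauchy. Let $u$ be the limit.

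A wave can touch the subgraph or epigraph of a $2L$-Lipschitz function only with a covector $\lambda(p,-1)$, where $\lambda>0$ and $|p|\le2L$. By Lemma 11, the subgraphs and epigraphs of the $u^k$ are therefore subflows and superflows. Lemma 7(c) gives a common modulus of continuity in time. Lemmas 7(a) and 11 show that $u$ solves the truncated equation.

By the time modulus, $|u|\le L-2$ on an interval whose length depends only on $L$ and our standing constants. There the truncation is inactive, and $u$ solves (E).

This construction can be restarted at any time, and overlapping solutions agree by (b). It yields a maximal solution. If $\|u(t)\|_{W^{1,\infty}}$ stayed bounded along a sequence $t\uparrow T^*<\infty$, we could continue past $T^*$. ∎

### 5.4 Parts (c) and (d)

**(c)** Suppose $T^*<\infty$ and $|u|\le R$. For $L\ge\max(20,50R)$, the function $u/L$ solves the equation with coefficients
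$$L^{-1}H_i(Lp,Lr,x),\qquad\sigma(Lp,Lr,x,t),\qquad L^{-1}f(Lp,Lr,x,t).$$
Truncate these with a fixed $\chi$ that equals $1$ near $\{1/9\le|p|\le9,\ |r|\le1/50\}$ and is supported in $\{1/10\le|p|\le10,\ |r|\le1/20\}$. On this support $L|p|\ge1+L|r|$. By (1.1), the bounds on the lifted coefficients are therefore independent of $L$.

Use Lemma 11 with $G=\{1/9<|p|<9\}$, and Proposition 10 with
$$K=\{1/4\le|z'|\le16,\ 0\le z_{n+1}\le65\},\qquad\ell=1+|z'|^2/4-z_{n+1},\qquad\delta=1/2.$$
The resulting time $\tau_0$ is independent of $L$. Fix $s\in[0,T^*)$ with $T^*-s<\tau_0$, and take $L\ge\operatorname{Lip}u(s)$.

Suppose $\operatorname{Lip}u\le4L$ on $[s,s')$. For the subgraph and epigraph of $u/L$, we have $z_{n+1}\le|z'|$ on $S_s$ and $z_{n+1}\le4|z'|$ on $S_t$. So the hypotheses of Proposition 10 hold for every $\varepsilon\le1$. Its conclusion at $|z'|=1$ gives $\operatorname{Lip}u\le2L$ on $[s,s')$.

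On the other hand, Proposition 12 with $v=u$ and $\varepsilon_0=0$ shows that a bound $2L$ at one time gives a bound $4L$ for a fixed further time. By continuation, $\operatorname{Lip}u\le2L$ on $[s,T^*)$. This contradicts (a).

**(d)** Constants may now be added to test functions. Let $\varphi$ be the test function with datum $\langle x-x_0\rangle$ at time $s$. By the characteristic construction, it exists on $\mathbb R^n$ for a time $\tau_1$ that is uniform in $x_0$ and $s\le T$. Its gradient and Hessian are bounded, and $|\varphi(\cdot,t)-\varphi(\cdot,s)|\le1$.

Let $s'<T^*$ with $s'\le s+\tau_1$, and put $R=\sup_{[s,s')}|u|$. Then $F(D^2\varphi,D\varphi,u,x,t)\le C_1(1+R)$. Hence
$$u-\varphi-C_1(1+R)(t-s)-\nu/(s'-t)$$
attains its maximum at $t=s$. Evaluate at $x_0$, let $\nu\to0$, and argue symmetrically from below. This gives
$$R\le\|u(s)\|_\infty+1+C_1\tau_1(1+R).$$
If $C_1\tau_1\le1/2$, then $R\le2\|u(s)\|_\infty+3$. So $u$ is bounded on bounded time intervals, and (c) gives $T^*=\infty$.

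If $v$ is a subsolution, then so is $v-\eta e^{C_2t}$ for $\eta\ge0$, where $C_2$ is the Lipschitz constant of $f$ in $r$. For equal drivers, (b) therefore improves to
$$v-u\le e^{C_2t}\sup(v(\cdot,0)-g)_+,$$
and symmetrically for supersolutions. This bound does not involve the Lipschitz constant of $g$. Approximating $g\in BUC$ uniformly by Lipschitz functions gives a uniformly convergent sequence of solutions. The limit is a solution, by the argument of Lemma 7(a), and it inherits this bound and continuity in $\mathbf W$. ∎

**Sharpness of the exponent.** Consider $u_t=\sin x\,\langle u_x\rangle^k$ with $k>1$ and $g=0$. Suppose $u$ is Lipschitz in $x$ on $[0,T]$. Then $|u_t|\le C|x|$. As $\lambda\to0$, a subsequence of $u(\lambda x,t)/\lambda$ converges to a spatially Lipschitz viscosity solution of $v_t=x\langle v_x\rangle^k$ with zero datum. Such solutions are unique, by finite speed of propagation. So $v=p(t)x$ with $\dot p=\langle p\rangle^k$. Since $p$ blows up in finite time, $T^*<\infty$.

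## 6. Proof of Theorem 3

For $\lambda\in\mathbb R$, let $u^\lambda$ be the solution with driver $\mathbf W$, datum $g$, and operator
$$F^\lambda=F+\lambda\sum_ie_iH_i.$$
Then $u^\lambda$ is also the solution for $F$ driven by the translate of $\mathbf W$ by $t\mapsto\lambda te$. This is clear for smooth drivers. It follows in general from Theorem 2 and the continuity of translation [FV, §9.4].

**Step 1: strict monotonicity.** We claim that, for every driver and all $\lambda<\lambda'$,
$$u^\lambda(x,t)\ge0,\quad t>0\qquad\Longrightarrow\qquad u^{\lambda'}(x,t)>0.\tag{6.1}$$

Let $A=\{u^\lambda\ge0\}$ and $B=\{u^{\lambda'}\le0\}$. Since $F^{\lambda'}\ge F^\lambda$, the set $B$ is also a superflow for $F^\lambda$. The slices $A_t$ are compact by Lemma 7(c). By Theorem 2(a), it therefore suffices to show that $A_t\cap B_t=\emptyset$ for small $t>0$.

Suppose instead that $x_k\in A_{t_k}\cap B_{t_k}$ with $t_k\downarrow0$. By Lemma 7(c), we may assume $x_k\to x_*\in\partial E$. Let $\mathsf d$ be the signed distance to $\partial E$, positive in $E$. It is $C^2$ near $x_*$. Put
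$$V=F^\lambda(D^2\mathsf d,D\mathsf d,x_*,0),\qquad\gamma=(\lambda'-\lambda)/3.$$

The wave with datum $\mathsf d$ has a characteristic through $(x_k,t_k)$. Let $y_k$ be its starting point, so that $y_k\to x_*$. Let $\Phi_k^\pm$ be the waves with data $\mathsf d\pm\mu|x-y_k|^2$. They share this characteristic, so
$$\Phi_k^+(x_k,t_k)=\Phi_k^-(x_k,t_k)=\mathsf d(y_k).$$
Choose $\mu$, then $r$, then $h$ small. For large $k$, on $\mathbb B_r(x_*)\times[0,h]$,
$$F^\lambda(D^2\Phi^+_k,D\Phi_k^+,x,t)\le V+\gamma,\qquad F^{\lambda'}(D^2\Phi^-_k,D\Phi_k^-,x,t)\ge V+2\gamma.$$

At time zero, $\Phi_k^+\ge0$ on $A_0$. On the lateral boundary, $\mu|x-y_k|^2\ge\mu r^2/4$, while Lemma 7(c) gives $\mathsf d\ge-o(1)$ on $A_t$ as $t\to0$. After decreasing $h$, we thus have $\Phi_k^++(V+\gamma)t\ge0$ on the part of the parabolic boundary that lies in $A$. Lemma 7(b) gives
$$\mathsf d(y_k)+(V+\gamma)t_k\ge0.$$
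The symmetric argument for $B$ gives $\mathsf d(y_k)+(V+2\gamma)t_k\le0$. This contradiction proves (6.1).

**Step 2: change of measure.** Fix a nonempty compact set $Q\subset\mathbb R^d\times(0,T]$. By (6.1), each of the functions
$$\lambda\mapsto\max_Qu^\lambda,\qquad\lambda\mapsto\min_Qu^\lambda$$
has at most one zero. They are jointly measurable in $\lambda$ and the Brownian path, by Theorem 2. Fubini's theorem gives, for almost every $\lambda$,
$$\mathbb P\big(\max_Qu^\lambda=0\big)=\mathbb P\big(\min_Qu^\lambda=0\big)=0.$$
By the Cameron–Martin theorem, the laws of $u^\lambda$ and $u$ on $[0,T]$ are equivalent. Hence, almost surely, $\max_Qu\ne0$ and $\min_Qu\ne0$.

Taking $Q$ to be a point and using Fubini's theorem again shows that $\{u=0\}$ almost surely has measure zero.

Next let $Q$ range over all closed rational balls in $\mathbb R^d\times(0,\infty)$. Almost surely, $u$ takes both signs in every such ball that contains a zero of $u$. Together with the assumptions on $g$, this gives $\{u=0\}=\partial\{u>0\}=\partial\{u<0\}$.

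Finally, if $u(\cdot,t)$ vanished on a ball, then (4.1) would make $u$ vanish on a space-time cylinder. This has just been excluded. ∎

## 7. Proof of Theorem 4

We adapt the supersolutions of [ESS, BSS, LS3]. Put $\xi=\sum_ia_i\dot W^{\varepsilon,i}$ and $\delta=\varepsilon^{2/3}$, and fix $\kappa\in(0,1)$.

**The travelling wave.** For small $b$, let $h_-<h_0<h_+$ be the roots of $h-h^3+b$. Put
$$q(z,b)=h_-+\frac{h_+-h_-}{1+e^{-(h_+-h_-)z/\sqrt2}}.$$
A direct calculation gives
$$q_{zz}+q-q^3+b=c(b)q_z,\qquad c(b)=-c_0h_0(b)=c_0b+O(b^3).$$
Also $q_z>0$ and $q_z+|q_{zz}|\le Ce^{-|z|}$, while $q_b,q_{zb},q_{bb}$ are bounded.

**The distance function.** Let $v^{\varepsilon,\kappa}$ solve the level-set mean curvature equation with forcing $c_0(\xi+2\kappa)|Dv|$ and datum $g$. Regard $\kappa t$ as an extra component of the driver. Theorem 2 and the continuity of the Young pairing [FV, §9.4] give
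$$\|v^{\varepsilon,\kappa}-u\|_\infty\to0\quad\text{as }(\varepsilon,\kappa)\to0.\tag{7.1}$$
Let $B=\{v^{\varepsilon,\kappa}\le-\kappa\}$ and $\mathsf d(x,t)=\min(1,\operatorname{dist}(x,B_t))$. This function is lower semicontinuous.

Suppose a smooth $\varphi$ touches $\mathsf d$ from below at a point $(x,t)$ with $0<\mathsf d<1$. Let $y\in B_t$ be nearest to $x$. Since $\varphi(\cdot,t)\le|\cdot-y|$ with equality at $x$, we have $|D\varphi|=1$ and $D^2\varphi\,D\varphi\cdot D\varphi\le0$. The translate $\varphi(\cdot+x-y,\cdot)$ has a local maximum on $B$ at $(y,t)$. The classical supersolution inequality for $1-\mathbf 1_B$ therefore gives, at $(x,t)$,
$$\varphi_t-\Delta\varphi\ge c_0(\xi+2\kappa)-c_0\|D\xi\|_\infty\,\mathsf d.\tag{7.2}$$

**The supersolution.** Choose a smooth $\theta$ with $0\le\theta'\le1$ and $|\theta''|\le C/\delta$, such that $\theta=-\delta$ on $[0,\delta/2]$ and $\theta(z)=z-2\delta$ for $z\ge3\delta/2$. We claim that, for small $\varepsilon$,
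$$\bar U=q\big(\theta(\mathsf d)/\varepsilon,\,b\big),\qquad b=\varepsilon(\xi+\kappa),$$
is a viscosity supersolution of the Allen–Cahn equation.

For $\varphi$ as in (7.2), substitute $q(\theta(\varphi)/\varepsilon,b)$ into the equation. At the contact point, the left side minus the right side, multiplied by $\varepsilon$, equals
$$\kappa+q_z\Big[\theta'(\varphi_t-\Delta\varphi)-\theta''-\frac{c(b)}\varepsilon\Big]+\frac{q_{zz}}\varepsilon(1-\theta'^2)+\varepsilon q_b(b_t-\Delta b)-2q_{zb}\theta'D\varphi\cdot Db-\varepsilon q_{bb}|Db|^2.\tag{7.3}$$
The last three terms are $o(1)$ by (1.4). For the others there are two cases.

* If $|\theta|<\delta/2$, then $\theta'=1$, $\theta''=0$ and $\mathsf d\le3\delta$. By (7.2) and (1.4), the bracket is at least $c_0\kappa-o(1)$.
* If $|\theta|\ge\delta/2$, then $q_z$ and $q_{zz}$ are $O(e^{-\delta/(2\varepsilon)})$, while the bracket is at least $-C/\varepsilon$.

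In both cases (7.3) is at least $\kappa-o(1)>0$. The same computation shows that $q(z_0/\varepsilon,b)$ is a classical supersolution for each constant $z_0$ with $|z_0|\ge\delta/2$.

We now check the viscosity inequality. In the open set $\{\mathsf d>0\}$ we may assume $\theta'>0$, by uniform approximation and stability. At a point with $\mathsf d<1$, each test function for $\bar U$ then has the form $q(\theta(\varphi)/\varepsilon,b)$, with $\varphi$ touching $\mathsf d$ from below. So (7.3) applies. At a point with $\mathsf d=1$, a test function also touches $q(\theta(1)/\varepsilon,b)$ from below.

It remains to treat a point $(x,t)$ with $\mathsf d=0$. There $\bar U=q(-\delta/\varepsilon,b)$ near $x$ at time $t$. Since $B$ does not nucleate, the same equality holds at points $(x,t_k)$ with $t_k\uparrow t$. So any test function has no larger Laplacian and no smaller time derivative than this classical supersolution. This proves the claim.

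**Conclusion.** At $t=0$ we have $b=\varepsilon\kappa$ and $h_\pm(b)=\pm1+\varepsilon\kappa/2+O(\varepsilon^2)$. For small $\varepsilon$:

* where $g\le-\kappa/2$, we have $U^\varepsilon\le-1+2e^{-\kappa/\varepsilon}\le\bar U$;
* elsewhere $\mathsf d$ is bounded below by a positive constant, so $\bar U\ge1\ge U^\varepsilon$.

The classical comparison principle gives $U^\varepsilon\le\bar U$. Hence $U^\varepsilon\le1+o(1)$ everywhere, and $U^\varepsilon\le-1+o(1)$ on $B$. By (7.1), $B$ contains $\{u\le-\eta\}$ once $\kappa$ and $\varepsilon$ are small. The lower bounds follow by changing the signs of $U^\varepsilon$, $g$ and the $a_i$. ∎

## References

[BKMZ] R. Buckdahn, C. Keller, J. Ma, J. Zhang, *Fully nonlinear stochastic and rough PDEs: classical and viscosity solutions*, Probab. Uncertain. Quant. Risk 5 (2020).

[BSS] G. Barles, H. M. Soner, P. E. Souganidis, *Front propagation and phase field theory*, SIAM J. Control Optim. 31 (1993).

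[CFO] M. Caruana, P. K. Friz, H. Oberhauser, *A (rough) pathwise approach to a class of non-linear stochastic partial differential equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011).

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

[DLN] N. Dirr, S. Luckhaus, M. Novaga, *A stochastic selection principle in case of fattening for curvature flow*, Calc. Var. Partial Differential Equations 13 (2001).

[ESS] L. C. Evans, H. M. Soner, P. E. Souganidis, *Phase transitions and generalized motion by mean curvature*, Comm. Pure Appl. Math. 45 (1992).

[Ev] L. C. Evans, *A geometric interpretation of the heat equation with multivalued initial data*, SIAM J. Math. Anal. 27 (1996).

[FGLS] P. K. Friz, P. Gassiat, P.-L. Lions, P. E. Souganidis, *Eikonal equations and pathwise solutions to fully non-linear SPDEs*, Stoch. Partial Differ. Equ. Anal. Comput. 5 (2017).

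[FV] P. K. Friz, N. B. Victoir, *Multidimensional Stochastic Processes as Rough Paths*, Cambridge University Press, 2010.

[G] Y. Giga, *Surface Evolution Equations: A Level Set Approach*, Birkhäuser, 2006.

[I] T. Ilmanen, *The level-set flow on a manifold*, Proc. Sympos. Pure Math. 54 (1993).

[IW] T. Ilmanen, B. White, *Fattening in mean curvature flow*, Ars Inveniendi Analytica (2025), Paper No. 4.

[LS1] P.-L. Lions, P. E. Souganidis, *Fully nonlinear stochastic partial differential equations*, C. R. Acad. Sci. Paris 326 (1998).

[LS2] P.-L. Lions, P. E. Souganidis, *Uniqueness of weak solutions of fully nonlinear stochastic partial differential equations*, C. R. Acad. Sci. Paris 331 (2000).

[LS3] P.-L. Lions, P. E. Souganidis, *The asymptotics of stochastically perturbed reaction-diffusion equations and front propagation*, arXiv:1909.05673.

[Se1] B. Seeger, *Homogenization of pathwise Hamilton–Jacobi equations*, arXiv:1605.00168.

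[Se2] B. Seeger, *Approximation schemes for viscosity solutions of fully nonlinear stochastic partial differential equations*, arXiv:1802.04740.

[So] P. E. Souganidis, *Pathwise solutions for fully nonlinear first- and second-order partial differential equations with multiplicative rough time dependence*, arXiv:1809.01748.

[SY] P. E. Souganidis, N. K. Yip, *Uniqueness of motion by mean curvature perturbed by stochastic noise*, Ann. Inst. H. Poincaré Anal. Non Linéaire 21 (2004).

[WZ] Z. Wu, A. Zhang, *Mean curvature flow with thermal fluctuations in dimensions two and higher*, arXiv:2611.13703.

[XZ] W. Xu, S. Zhou, *Generalised stochastic curvature flow in $d\ge2$, and sharp interface limit for the stochastic Allen–Cahn equation with nonlinear diffusion*, arXiv:2608.11695.
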